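# Uniform exponential mixing for convex cocompact hyperbolic manifolds from a Poincaré inequality on the limit set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Sarkar's theorem that the geodesic flows on the congruence covers of a convex cocompact hyperbolic manifold mix at a uniform exponential rate. The proof uses no symbolic coding and no Dolgopyat operators. One Poincaré inequality on the limit set gives a contraction at all frequencies, for every unitary representation with a spectral gap. The result holds for every expanding family of finite covers.

## 1. Introduction

Let $n\ge2$ and let $\Gamma<G=\mathrm{SO}(n,1)^\circ$ be torsion-free, convex cocompact and Zariski dense. Let $g_t$ be the geodesic flow on $T^1\mathbb H^n=G/M$. Let $m$ be the Bowen–Margulis–Sullivan measure, normalized to have mass one on $X=\Gamma\backslash T^1\mathbb H^n$. We also write $m$ for its lift to any cover of $X$.

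In the *arithmetic setting*, $\mathbb K$ is a totally real number field with ring of integers $\mathcal O$, and $G=\mathbf G(\mathbb R)^\circ$. Here $\mathbf G=\mathrm{SO}_Q$ for a quadratic form $Q$ over $\mathbb K$ that has signature $(n,1)$ at one real place and is definite at the others. Let $\tilde\pi:\tilde{\mathbf G}\to\mathbf G$ be the simply connected cover, with $\tilde{\mathbf G}\subset\mathrm{GL}_l$, and assume that $\tilde\Gamma=\tilde\pi^{-1}(\Gamma)$ lies in $\tilde{\mathbf G}(\mathcal O)$. For a nonzero ideal $\mathfrak q\subset\mathcal O$ of norm $N(\mathfrak q)$, let $\pi_{\mathfrak q}$ be reduction modulo $\mathfrak q$, and put
$$\Gamma_{\mathfrak q}=\tilde\pi(\tilde\Gamma\cap\ker\pi_{\mathfrak q}),\qquad X_{\mathfrak q}=\Gamma_{\mathfrak q}\backslash G/M .$$

**Theorem A** (Sarkar [S19, Theorem 1.1]). *In the arithmetic setting there are $\eta,C>0$ and a nonzero proper ideal $\mathfrak q_0$ with the following property. For all square-free $\mathfrak q$ coprime to $\mathfrak q_0$, all $\phi,\psi\in C^1(X_{\mathfrak q},\mathbb R)$ and all $t\ge0$,*
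$$\left|\int_{X_{\mathfrak q}}(\phi\circ g_t)\,\psi\,dm-\frac{m(\phi)\,m(\psi)}{m(X_{\mathfrak q})}\right|\le C\,N(\mathfrak q)^Ce^{-\eta t}\|\phi\|_{C^1}\|\psi\|_{C^1}.$$

The statement in [S19] also assumes that the adjoint traces of $\tilde\Gamma$ generate $\mathcal O$. We do not need this.

### Previous work

For a single manifold, exponential mixing is due to Stoyanov [St], using Dolgopyat's method [D]. Khalil [K] gave a proof without coding, based on additive combinatorics.

Theorem A for $n=2$ is due to Oh and Winter [OW], building on Bourgain, Gamburd and Sarnak [BGS]. For critical exponent above $(n-1)/2$ there are proofs by representation theory [MO, EO]. Sarkar proved the general case [S19], and extended it to the frame flow [S22] and to groups with cusps [S26]. For surfaces, Soares [So] derived uniform resonance-free strips from two-sided expansion of the covering graphs.

The proofs in [OW, S19, S22, S26] share one plan:

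1. Code the flow symbolically.
2. Treat high frequencies with Dolgopyat's operators.
3. Treat low frequencies with an $L^2$-flattening argument on the finite quotients.
4. Continue a Laplace transform analytically.

In higher dimensions, step 3 also requires proving that certain "return trajectory subgroups" are Zariski dense. I know of no earlier proof of Theorem A, valid for all critical exponents, that follows a different plan.

### What is new

The contribution of this paper is a much shorter proof, which gives a more general statement.

Fix a finite symmetric generating set $S$ of $\Gamma$ containing the identity $e$. Let $\rho$ be a unitary representation of $\Gamma$ on a separable complex Hilbert space $V$, and let $\Pi$ be the orthogonal projection onto the invariant vectors. We say that $\rho$ has *gap* $\kappa>0$ if
$$\sum_{\gamma\in S}|\rho(\gamma)\xi-\xi|^2\ge\kappa\,|\xi-\Pi\xi|^2\qquad(\xi\in V).\tag{1}$$
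A map $\Phi:T^1\mathbb H^n\to V$ is *equivariant* if $\Phi(\gamma v)=\rho(\gamma)\Phi(v)$ for $\gamma\in\Gamma$. We write $\|\Phi\|_{\rm Lip}$ for the sum of its supremum norm and its Lipschitz constant.

**Theorem B.** *For each $\kappa>0$ there are $\eta,C>0$, depending only on $\Gamma,S,\kappa$, such that for every $\rho$ with gap $\kappa$, all equivariant bounded Lipschitz maps $\Phi,\Psi$, and all $t\ge0$,*
$$\left|\int_X\langle\Psi,\Phi\circ g_t\rangle\,dm-\Big\langle\int_X\Pi\Psi\,dm,\int_X\Pi\Phi\,dm\Big\rangle\right|\le Ce^{-\eta t}\|\Phi\|_{\rm Lip}\|\Psi\|_{\rm Lip}.$$

No arithmetic is assumed in Theorem B. Its proof uses only elementary hyperbolic geometry and the classical properties of Patterson–Sullivan measure recalled in Section 3. In particular, it does not assume mixing of $X$, the Ruelle–Perron–Frobenius theorem, or any Dolgopyat estimate. We do not treat frame flows or cusps.

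To pass to Theorem A we quote the expansion theorem of Salehi Golsefidy and Varjú, as [S19] does. We apply it once, to $\tilde\Gamma$ itself. The final remark shows that a gap hypothesis is necessary in Theorem B.

### Method and credit

A partition of unity and the flow define an explicit Markov chain on the limit set (Section 4). At each frequency, its twisted transition operator decreases the squared $L^2$ norm by a Dirichlet energy, and contracts a Sobolev seminorm up to a lower order term. A Poincaré inequality joins these two facts into a strict contraction (Section 5). Plancherel's theorem then gives mixing (Section 6).

Several ideas come from earlier work.

- Norms that depend on the frequency, and $L^2$ contraction from non-integrability, are Dolgopyat's [D].
- Oh and Winter [OW] observed that a locally constant unitary twist is harmless at high frequency.
- Lemma 4 is an inequality of Lasota–Yorke type [LY]. For smooth measures, $L^2$ Sobolev spaces were used for such operators by Tsujii [T].
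- Lemma 5 is a quantitative form of the Hopf and cross-ratio argument used by Babillot [B].
- Twisted transfer operators were related to almost invariant vectors by Coulon, Dal'Bo and Sambusetti [CDS].

## 2. Theorem B implies Theorem A

Let $\Gamma'<\Gamma$ have finite index. Let $V=\ell^2(\Gamma'\backslash\Gamma)$, with the uniform probability measure, and let $\rho$ act by right translation. Then $\Pi$ takes the mean.

A $C^1$ function $\phi$ on $X'=\Gamma'\backslash T^1\mathbb H^n$ defines an equivariant map by $\Phi(v)(\Gamma'\gamma)=\phi(\gamma v)$. Its norm $\|\Phi\|_{\rm Lip}$ is at most a fixed multiple of $\|\phi\|_{C^1}$. Define $\Psi$ from $\psi$ in the same way. Suppose that $\rho$ has gap $\kappa$. Multiplying Theorem B by $[\Gamma:\Gamma']=m(X')$ gives
$$\left|\int_{X'}(\phi\circ g_t)\psi\,dm-\frac{m(\phi)m(\psi)}{m(X')}\right|\le C\,[\Gamma:\Gamma']\,e^{-\eta t}\|\phi\|_{C^1}\|\psi\|_{C^1}.\tag{2}$$

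**Expansion theorem** [SV, Corollary 6]. *Let a finite symmetric set $\tilde S\subset\mathrm{GL}_l(\mathbb K)$ generate a group $\tilde\Gamma$ whose Zariski closure is semisimple. Then the Cayley graphs of $\pi_{\mathfrak q}(\tilde\Gamma)$ with respect to $\pi_{\mathfrak q}(\tilde S)$ form a family of expanders, as $\mathfrak q$ ranges over the square-free ideals coprime to some fixed nonzero ideal $\mathfrak q_0$.*

Apply this with $\tilde S=\tilde\pi^{-1}(S)$. The Zariski closure of $\tilde\Gamma$ has full dimension, so it is the semisimple group $\tilde{\mathbf G}$. By the discrete Cheeger inequality, the regular representations of the groups $\pi_{\mathfrak q}(\tilde\Gamma)$ have a uniform gap.

The group $\Gamma_{\mathfrak q}\backslash\Gamma$ is a quotient of $\pi_{\mathfrak q}(\tilde\Gamma)$. Hence $\ell^2(\Gamma_{\mathfrak q}\backslash\Gamma)$ also has a uniform gap, and $[\Gamma:\Gamma_{\mathfrak q}]\le N(\mathfrak q)^{l^2}$. Now (2) gives Theorem A. ∎

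The rest of the paper proves Theorem B. Constants $c,C>0$, and those implied by $\lesssim$ and $\asymp$, depend only on $\Gamma,S,\kappa$ unless a subscript shows otherwise.

## 3. Geometric preliminaries

We use the ball model with origin $o$. On the closed ball, $|x-y|$ is Euclidean distance and $B(x,r)$ is an open Euclidean ball. For $x$ in the unit sphere, let
$$P(a,x)=\frac{1-|a|^2}{|x-a|^2}.$$
The function $\log P(\cdot,x)$ vanishes at $o$, is $1$-Lipschitz for the hyperbolic distance $d$, and grows at unit speed along geodesics heading to $x$. Also $1-|a|^2\asymp e^{-d(o,a)}$. The conformal derivative of $\gamma\in G$ on the sphere satisfies
$$|\gamma'(x)|=P(\gamma^{-1}o,x),\qquad|\gamma x-\gamma y|^2=|\gamma'(x)|\,|\gamma'(y)|\,|x-y|^2.\tag{3}$$
Put $\tau_\gamma=\log|\gamma'|$. Let $\Lambda$ be the limit set of $\Gamma$.

**Lemma 1.** *There is $r_0>0$ such that $\Lambda\setminus B(x,r_0)$ affinely spans $\mathbb R^n$ for every $x$.*

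*Proof.* The vectors $(x,1)$, $x\in\Lambda$, span a nonzero $\Gamma$-invariant subspace of $\mathbb R^{n,1}$. By Zariski density it is $G$-invariant, so it is the whole space. Thus $\Lambda$ contains an affine basis of $\mathbb R^n$. In particular $\Gamma$ is non-elementary, so $\Lambda$ has no isolated points. Perturbing the basis gives a second one in $\Lambda$, disjoint from the first. A ball of small enough radius misses one of the two. ∎

**Patterson–Sullivan measure.** Let $\delta>0$ be the critical exponent. The Patterson–Sullivan measure $\mu$ has support $\Lambda$ and, since $\Gamma$ is convex cocompact, satisfies [Su]
$$\mu(\gamma Y)=\int_Y|\gamma'|^\delta d\mu,\qquad\mu(B(x,r))\asymp r^\delta\qquad(\gamma\in\Gamma,\ x\in\Lambda,\ 0<r\le1).\tag{4}$$
Consequently, for $x\in\Lambda$, $\lambda\ge1$ and $0<r\le1$,
$$\int\frac{\min(1,\lambda|x-y|)^2}{|x-y|^{\delta+1}}\,d\mu(y)\lesssim\lambda,\qquad\int_{B(x,r)}|x-y|^2\,d\mu(y)\gtrsim r^{\delta+2}.\tag{5}$$
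The first bound follows by summing over dyadic annuli. The second holds because $B(x,r)\setminus B(x,cr)$ has measure $\gtrsim r^\delta$ for a small fixed $c$.

**Hopf coordinates.** Write $v\in T^1\mathbb H^n$ as $(x,z,s)$. Here $x$ is the forward endpoint, $z$ is the backward endpoint, and $s=\log P(a,x)$, where $a$ is the base point of $v$. Then
$$g_t(x,z,s)=(x,z,s+t),\qquad\gamma(x,z,s)=(\gamma x,\gamma z,s-\tau_\gamma(x)).$$
After scaling $\mu$,
$$dm=|x-z|^{-2\delta}\,d\mu(x)\,d\mu(z)\,ds .$$
This measure is invariant under $\Gamma$ and $g_t$.

For every $\varepsilon>0$ and all $s\in\mathbb R$,
$$d\big((x,z,s),(x,-x,s)\big)\lesssim_\varepsilon e^{-s}\qquad\text{if }|x-z|\ge\varepsilon.\tag{6}$$
To see this, pass to the upper half-space with $x=\infty$ and $o$ at height one. The two vectors are vertical, at height $e^s$, and at Euclidean distance $O(1/\varepsilon)$ from each other.

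**A partition of unity.** All geodesics whose endpoints are at least $r_0$ apart meet a fixed hyperbolic ball $B_0$. Take a larger ball that contains $\gamma B_0$ for all $\gamma\in S$ and whose $\Gamma$-translates cover the convex hull of $\Lambda$. Let $\chi_0\ge0$ be a compactly supported Lipschitz function equal to $1$ on this ball. Put
$$\chi=\chi_0\Big/\max\Big(1,\sum_{\gamma\in\Gamma}\chi_0\circ\gamma\Big),$$
and regard $\chi$ as a Lipschitz function on $T^1\mathbb H^n$. It has three properties.

- **(χ1)** $\sum_\gamma\chi(\gamma v)=1$ on the support of $m$. So integration over $X$ is integration against the probability measure $\chi\,dm$.
- **(χ2)** If $|x-z|\ge r_0$, there is $s$ such that $\chi(\gamma(x,z,s))>0$ for all $\gamma\in S$.
- **(χ3)** There are $R>0$ and $r_1\in(0,1)$ such that every $(x,z,s)\in\operatorname{supp}\chi$ is based within distance $R$ of $o$, and satisfies $|s|\le R$ and $|x-z|\ge3r_1$.

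Disintegrate $\chi\,dm=dm_x\,d\nu(x)$ over the forward endpoint. Explicitly,
$$h(x)=\iint\frac{\chi(x,z,s)}{|x-z|^{2\delta}}\,d\mu(z)\,ds,\qquad d\nu=h\,d\mu,\qquad dm_x=\frac{\chi(x,z,s)}{h(x)|x-z|^{2\delta}}\,d\mu(z)\,ds .$$
The function $h$ is Lipschitz by (χ3), and positive on $\Lambda$ by (χ2) and Lemma 1. So $\nu$ and all the $m_x$ are probability measures, and $\nu\asymp\mu$.

For a bounded Lipschitz function $\Psi$ on $T^1\mathbb H^n$, scalar or vector valued, define
$$u_\Psi(x,s)=\int\frac{(\chi\Psi)(x,z,s)}{h(x)|x-z|^{2\delta}}\,d\mu(z)\qquad(x\in\Lambda,\ s\in\mathbb R).\tag{7}$$
Hopf coordinates are smooth and $\chi$ has compact support. Hence $\|u_\Psi\|_{\rm Lip}\lesssim\|\Psi\|_{\rm Lip}$, and $u_\Psi$ vanishes for $|s|>R$. Let $H=u_1$. Then $H\ge0$ and $\int H(x,s)\,ds=1$.

## 4. A Markov chain on the limit set

For $T\ge0$ and $\gamma\in\Gamma$, define
$$p^T_\gamma(x)=\int\chi(\gamma g_{-T}v)\,dm_x(v).$$
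We think of this as the probability of a jump from $x$ to $\gamma x$. For fixed $T$ these functions are nonnegative and Lipschitz, all but finitely many vanish identically, and their sum is $1$. Put
$$\ell_z(x,y)=\log\frac{|x-z|^2}{|y-z|^2}.$$

**Lemma 2.**

(a) *For every nonnegative or integrable function $\varphi$ on $\Lambda$,*
$$\sum_\gamma\int p_\gamma^T(x)\,\varphi(\gamma x)\,d\nu(x)=\int\varphi\,d\nu .$$

(b) *If $\gamma\in S$, then $p^0_\gamma>0$ on $\Lambda$.*

(c) *There is $T_0$ with the following property. Let $T\ge T_0$, let $v=(x,z,s)$ satisfy $\chi(v)\chi(\gamma g_{-T}v)\neq0$, and let $y$ be a point of the sphere with $|x-y|\le r_1$. Then, with constants independent of $T$,*
$$|\gamma'(y)|\asymp e^{-T},\qquad|\gamma'(y)|\le\tfrac14,\qquad|\tau_\gamma(y)-\tau_\gamma(x)-\ell_z(x,y)|\lesssim e^{-T}|x-y|.$$

*Proof.* (a) Write $v^+$ for the forward endpoint of $v$. Substituting $w=\gamma g_{-T}v$ gives
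$$\sum_\gamma\int\chi(v)\chi(\gamma g_{-T}v)\varphi(\gamma v^+)\,dm(v)=\sum_\gamma\int\chi(\gamma^{-1}g_Tw)\chi(w)\varphi(w^+)\,dm(w).$$
By (χ1) the right side is $\int\varphi\,d\nu$.

(b) This follows from (χ2), Lemma 1 and $\operatorname{supp}\mu=\Lambda$.

(c) The point $a=\gamma^{-1}o$ is within distance $R$ of the base point of $g_{-T}v$. Hence $1-|a|^2\asymp e^{-T}$ and $P(a,z)\ge e^{T-2R}$. Together these give $|a-z|\lesssim e^{-T}$.

For large $T$ we therefore have $|a-z|\le r_1$, so the Euclidean segments $[x,y]$ and $[a,z]$ are at least $r_1$ apart. By (3), $|\gamma'(y)|\asymp e^{-T}$, which is at most $\frac14$ for large $T$. Also by (3), $\tau_\gamma(y)-\tau_\gamma(x)=\ell_a(x,y)$. The second derivatives of $(w,w')\mapsto\log|w-w'|^2$ are bounded on $[x,y]\times[a,z]$. So
$$|\ell_a(x,y)-\ell_z(x,y)|\lesssim|a-z|\,|x-y|\lesssim e^{-T}|x-y|.\qquad∎$$

Choose $\beta\in(0,1)$ such that $\beta\sup|\gamma'|\le\frac14$ whenever $p^0_\gamma\not\equiv0$. Fix the weights
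$$p_\gamma=(1-\beta)\,p_\gamma^{T_0}+\beta\,p^0_\gamma .$$
They sum to $1$, and $p_\gamma\gtrsim1$ for $\gamma\in S$. Moreover $p_\gamma|\gamma'|\le\frac14(p_\gamma^{T_0}+p_\gamma^0)$. So Lemma 2(a) gives, for $\varphi\ge0$,
$$\sum_\gamma\int p_\gamma\,(\varphi\circ\gamma)\,d\nu=\int\varphi\,d\nu,\qquad\sum_\gamma\int p_\gamma\,|\gamma'|\,(\varphi\circ\gamma)\,d\nu\le\frac12\int\varphi\,d\nu.\tag{8}$$

## 5. The contraction estimate

Let $\rho$ have gap $\kappa$. Let $b\in\mathbb R$ and put $\langle b\rangle=\max(1,|b|)$. Write $\|\cdot\|$ for the norm of $L^2(\Lambda,\nu;V)$. Define
$$U^b_\gamma f(x)=e^{ib\tau_\gamma(x)}\rho(\gamma)^{-1}f(\gamma x),\qquad H_b(x)=\int e^{ibs}H(x,s)\,ds,$$
and
$$L_bf=\sum_\gamma p_\gamma\,U^b_\gamma f,\qquad K_bf=H_b\;\Pi\!\int\overline{H_b}\,f\,d\nu,\qquad A_b=\tfrac12(L_b+1-K_b).$$
The operator $L_b$ is the twisted transition operator. The term $K_b$ removes the fixed vectors of $L_0$ that come from the main term in Theorem B.

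We have $|H_b|\le1$, $|H_b-1|\le R|b|$ and $\|H_b\|_{\rm Lip}\lesssim1$. The operator $K_b$ is self-adjoint, with $\langle K_bf,f\rangle=|\Pi\int\overline{H_b}f\,d\nu|^2$. Hence $0\le K_b\le1$.

Define the *energy*
$$E_b(f)=\sum_{\gamma\in S}\|U^b_\gamma f-f\|^2+\langle K_bf,f\rangle .$$
We have $U^b_{\gamma_1}U^b_{\gamma_2}=U^b_{\gamma_2\gamma_1}$, and $\|U_\gamma^b\|\lesssim_\gamma1$ by (4). Induction on word length gives
$$\|U_\gamma^bf-f\|^2\lesssim_\gamma E_b(f)\qquad(\gamma\in\Gamma).\tag{9}$$

We measure regularity by a Sobolev seminorm of order $\frac12$:
$$D_f(x)=\int\frac{|f(x)-f(y)|^2}{|x-y|^{\delta+1}}\,d\mu(y),\qquad[f]^2=\int D_f\,d\nu,\qquad[f]_b^2=\frac{[f]^2}{\langle b\rangle}.$$
By (5), $[f]\lesssim\|f\|_{\rm Lip}$. For a Borel set $Y\subset\Lambda$, changing variables from $y$ to $\gamma y$ by (3) and (4) gives
$$\int_Y\frac{|f(\gamma x)-f(\gamma y)|^2}{|x-y|^{\delta+1}}\,d\mu(y)\le\Big(\sup_{y\in Y}|\gamma'(x)|^{\frac{1+\delta}2}|\gamma'(y)|^{\frac{1-\delta}2}\Big)D_f(\gamma x).\tag{10}$$

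In the rest of this section, $f\in L^2(\Lambda,\nu;V)$ and $[f]<\infty$. No constant depends on $b$, $\rho$ or $f$.

**Lemma 3.** $\|A_bf\|^2\le\|f\|^2-c_1E_b(f)$ *for some* $c_1>0$.

*Proof.* For vectors $\xi_\gamma$ in a Hilbert space,
$$\sum_\gamma p_\gamma|\xi_\gamma|^2-\Big|\sum_\gamma p_\gamma\xi_\gamma\Big|^2=\frac12\sum_{\gamma_1,\gamma_2}p_{\gamma_1}p_{\gamma_2}|\xi_{\gamma_1}-\xi_{\gamma_2}|^2\ge\sum_{\gamma\in S}p_ep_\gamma|\xi_\gamma-\xi_e|^2 .$$
Take $\xi_\gamma=U^b_\gamma f(x)$ and integrate using (8). This gives
$$\|L_bf\|^2\le\|f\|^2-c\sum_{\gamma\in S}\|U^b_\gamma f-f\|^2.$$
Since $0\le K_b\le1$, we also have $\|(1-K_b)f\|^2\le\|f\|^2-\langle K_bf,f\rangle$. Average the two inequalities and use convexity of $\|\cdot\|^2$. ∎

**Lemma 4.** $[A_bf]_b^2\le\frac56[f]_b^2+C_1\|f\|^2$ *for some* $C_1$.

*Proof.* Only the finitely many $\gamma$ with $p_\gamma\not\equiv0$ occur. Put $w_\gamma=p_\gamma e^{ib\tau_\gamma}$. Then $L_bf(x)-L_bf(y)=\Delta_1+\Delta_2$, where
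$$\Delta_1=\sum_\gamma w_\gamma(x)\rho(\gamma)^{-1}\big(f(\gamma x)-f(\gamma y)\big),\qquad\Delta_2=\sum_\gamma\big(w_\gamma(x)-w_\gamma(y)\big)\rho(\gamma)^{-1}f(\gamma y).$$
We estimate both terms in $L^2$ of the measure $|x-y|^{-\delta-1}d\mu(y)\,d\nu(x)$.

By convexity, the squared norm of $\Delta_1$ is at most $\sum_\gamma\int p_\gamma D_{f\circ\gamma}\,d\nu$. By uniform continuity there is a fixed $r_2>0$ such that the supremum in (10), for $Y=\Lambda\cap B(x,r_2)$, is at most $|\gamma'(x)|+\frac18$. Outside this ball the kernel $|x-y|^{-\delta-1}$ is bounded. Therefore
$$D_{f\circ\gamma}(x)\le\big(|\gamma'(x)|+\tfrac18\big)D_f(\gamma x)+C\big(|f(\gamma x)|^2+\|f\|^2\big).$$
By (8), the squared norm of $\Delta_1$ is at most $\frac58[f]^2+C\|f\|^2$.

Next, $|w_\gamma(x)-w_\gamma(y)|\lesssim\min(1,\langle b\rangle|x-y|)$. Integrating first in $x$ and using (5), we find that the squared norm of $\Delta_2$ is $\lesssim\langle b\rangle\|f\|^2$.

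Thus $[L_bf]_b\le\frac45[f]_b+C\|f\|$. Also $[K_bf]\le[H_b]\,\|f\|\lesssim\|f\|$. Hence $[A_bf]_b\le\frac9{10}[f]_b+C\|f\|$. The lemma follows on squaring, since $(\frac9{10})^2<\frac56$. ∎

The next lemma is the main step. It says that a function which is regular at scale $1/\langle b\rangle$ cannot have small energy.

**Lemma 5 (Poincaré inequality).** *For each $\varepsilon>0$ there is $C_\varepsilon$ such that*
$$\|f\|^2\le\varepsilon\,[f]_b^2+C_\varepsilon E_b(f).$$

*Proof.* Put $r=r_1/\langle b\rangle$ and $E=E_b(f)$. We bound from above and below the quantity
$$I=r^{-\delta}\int_\Lambda\int_{B(x,r)}\int\big|e^{ib\ell_z(x,y)}f(x)-f(y)\big|^2\,dm_x(z,s)\,d\mu(y)\,d\nu(x).$$

*Step 1. For every $T\ge T_0$,*
$$I\le Ce^{-T}\big([f]_b^2+\|f\|^2\big)+C_TE,\tag{11}$$
*where $C$ does not depend on $T$.*

Let $v=(x,z,s)$ and $\gamma$ satisfy $\chi(v)\chi(\gamma g_{-T}v)\ne0$, and let $y\in B(x,r)$. Since $\rho$ is unitary,
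$$\big|e^{ib(\tau_\gamma(y)-\tau_\gamma(x))}U^b_\gamma f(x)-U^b_\gamma f(y)\big|=|f(\gamma x)-f(\gamma y)|.$$
By Lemma 2(c) and $|b|r\le1$, the exponential here differs from $e^{ib\ell_z(x,y)}$ by $O(e^{-T})$. So
$$\big|e^{ib\ell_z(x,y)}f(x)-f(y)\big|\le|f(\gamma x)-f(\gamma y)|+|U^b_\gamma f-f|(x)+|U^b_\gamma f-f|(y)+Ce^{-T}|f(x)|.$$

Insert $1=\sum_\gamma\chi(\gamma g_{-T}v)$ into $I$ and use the square of this inequality. By (4), the last term contributes $\lesssim e^{-2T}\|f\|^2$. The two middle terms contribute at most $C_TE$, by (4) and (9), because only finitely many $\gamma$ occur for a given $T$.

For the first term, (10) and Lemma 2(c) give
$$r^{-\delta}\int_{B(x,r)}|f(\gamma x)-f(\gamma y)|^2d\mu(y)\le r\int_{B(x,r)}\frac{|f(\gamma x)-f(\gamma y)|^2}{|x-y|^{\delta+1}}\,d\mu(y)\lesssim re^{-T}D_f(\gamma x).$$
By Lemma 2(a), its contribution is at most a constant times
$$re^{-T}\sum_\gamma\int p^T_\gamma(x)D_f(\gamma x)\,d\nu(x)=re^{-T}[f]^2\le e^{-T}[f]_b^2 .$$
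This proves (11).

*Step 2.*
$$\min(1,b^2)\,\|f\|^2\lesssim I.\tag{12}$$

Put $\sigma_x(z)=z/(1-x\cdot z)$. For points of the unit sphere we have the exact identity
$$e^{-\ell_z(x,y)}=\frac{1-y\cdot z}{1-x\cdot z}=1+(x-y)\cdot\sigma_x(z).$$
Let $y\in B(x,r)$, and let $(z,s)$ and $(z',s')$ lie in the support of $m_x$. By (χ3), $|\ell_z(x,y)|\le|x-y|/r_1\le1/\langle b\rangle$, and likewise for $z'$. In particular $|b(\ell_z-\ell_{z'})|\le2<\pi$. It follows that
$$\big|e^{ib\ell_z}-e^{ib\ell_{z'}}\big|\gtrsim|b|\,|\ell_z-\ell_{z'}|\gtrsim|b|\,\big|e^{-\ell_z}-e^{-\ell_{z'}}\big|=|b|\,\big|(x-y)\cdot(\sigma_x(z)-\sigma_x(z'))\big|.$$

Consider the continuous function
$$\Theta(x,w)=\iint\big|w\cdot(\sigma_x(z)-\sigma_x(z'))\big|^2\,dm_x(z,s)\,dm_x(z',s')\qquad(x\in\Lambda,\ w\in\mathbb R^n).$$
Suppose that $\Theta(x,w)=0$ with $w\ne0$. Then $w\cdot\sigma_x(z)$ equals a constant $\alpha$ on the support of $m_x$. By (χ2), this holds for all $z\in\Lambda\setminus B(x,r_0)$. That set then satisfies the nontrivial affine equation $(w+\alpha x)\cdot z=\alpha$, contrary to Lemma 1. By compactness, $\Theta(x,w)\gtrsim|w|^2$.

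Now use
$$\big|e^{ib\ell_z}-e^{ib\ell_{z'}}\big|\,|f(x)|\le\big|e^{ib\ell_z}f(x)-f(y)\big|+\big|e^{ib\ell_{z'}}f(x)-f(y)\big|.$$
Squaring and integrating against $m_x\times m_x$ gives
$$b^2|x-y|^2|f(x)|^2\lesssim\int\big|e^{ib\ell_z(x,y)}f(x)-f(y)\big|^2dm_x .$$
Integrate in $y$ and $x$. By (5), $b^2r^2\|f\|^2\lesssim I$, which is (12).

*Step 3.*
$$\|f\|^2\lesssim I+E.\tag{13}$$

For $|b|\ge1$ this follows from (12). Let $|b|<1$, so that $r=r_1$. By (12), $b^2\|f\|^2\lesssim I$. We may therefore replace $b$ by $0$ in the phase of $I$, in (9) and in $\langle K_bf,f\rangle$, at a cost bounded by a multiple of $I$. With $f_0=\int f\,d\nu$, this gives
$$\iint_{|x-y|<r_1}|f(x)-f(y)|^2\,d\nu\,d\nu\lesssim I,\qquad\|U^0_\gamma f-f\|^2\lesssim_\gamma I+E,\qquad|\Pi f_0|^2\lesssim I+E.\tag{14}$$

The open sets $W_\gamma=\{(x,y):|\gamma x-\gamma y|<r_1\}$ cover $\Lambda\times\Lambda$. Indeed, if $\gamma^{-1}o$ tends to a point of $\Lambda\setminus\{x,y\}$, then $|\gamma x-\gamma y|\to0$ by (3). Fix a finite subcover. On each of its sets $W_\gamma$, use
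$$|f(x)-f(y)|\le|f(\gamma x)-f(\gamma y)|+|U^0_\gamma f-f|(x)+|U^0_\gamma f-f|(y).$$
Changing variables in the first term and applying (14), we obtain
$$\|f-f_0\|^2\le\iint|f(x)-f(y)|^2\,d\nu\,d\nu\lesssim I+E .$$
For $\gamma\in S$ it follows that
$$|\rho(\gamma)f_0-f_0|^2=\|U^0_\gamma f_0-f_0\|^2\lesssim\|f-f_0\|^2+\|U^0_\gamma f-f\|^2\lesssim I+E .$$
The gap (1), which is used only here, gives $|f_0-\Pi f_0|^2\lesssim I+E$. We have now bounded $f-f_0$, $f_0-\Pi f_0$ and $\Pi f_0$. This proves (13).

Finally, (11) and (13) give $\|f\|^2\le Ce^{-T}([f]_b^2+\|f\|^2)+C_TE$. Choose $T\ge T_0$ with $Ce^{-T}\le\frac12\min(1,\varepsilon)$, and absorb the term $\|f\|^2$ into the left side. ∎

**Proposition 6.** *There is $\theta\in(0,1)$ such that, for all $b\in\mathbb R$ and $j\ge0$,*
$$\|A_b^jf\|^2\le\theta^j\big(\|f\|^2+[f]^2\big).$$

*Proof.* Apply Lemma 4, and then Lemma 5 with $\varepsilon=1/(12(C_1+1))$:
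$$[A_bf]_b^2+\|f\|^2\le\tfrac56[f]_b^2+(C_1+1)\|f\|^2\le\tfrac{11}{12}[f]_b^2+C_2E_b(f).$$
Let $C_3=\max(12,C_2/c_1)$. Adding $C_3$ times Lemma 3 removes the energy:
$$[A_bf]_b^2+C_3\|A_bf\|^2\le\tfrac{11}{12}[f]_b^2+(C_3-1)\|f\|^2\le\theta\big([f]_b^2+C_3\|f\|^2\big),$$
where $\theta=1-1/C_3$. Iterate, and divide by $C_3$. ∎

## 6. Proof of Theorem B

Subtract the constant $\int_X\Pi\Phi\,dm$ from $\Phi$ and rescale. We may then assume that $\int_X\Pi\Phi\,dm=0$ and $\|\Phi\|_{\rm Lip}\le1$.

For $x\in\Lambda$, put $F(x,s)=\Phi(x,-x,s)$. For a continuous compactly supported function $u:\Lambda\times\mathbb R\to V$, define
$$\mathcal C_t(u)=\iint\langle u(x,s),F(x,s+t)\rangle\,d\nu(x)\,ds,\qquad\|u\|_*=\iint e^{-s}|u(x,s)|\,d\nu(x)\,ds .$$
By (6) and (χ3), $\Phi(g_tv)=F(x,s+t)+O(e^{-t})$ for $v=(x,z,s)\in\operatorname{supp}\chi$. So for every equivariant $\Psi$ and every real $t$,
$$\int_X\langle\Psi,\Phi\circ g_t\rangle\,dm=\mathcal C_t(u_\Psi)+O\big(e^{-t}\|\Psi\|_\infty\big),\tag{15}$$
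with $u_\Psi$ as in (7). It remains to bound $\mathcal C_t(u_\Psi)$.

**The operators in the time variable.** Define
$$\mathcal U_\gamma u(x,s)=\rho(\gamma)^{-1}u(\gamma x,s-\tau_\gamma(x)),\qquad\mathcal Lu=\sum_\gamma p_\gamma\,\mathcal U_\gamma u,$$
$$\mathcal Ku(x,s)=\int H(x,s-t')\,\xi_u(t')\,dt',\qquad\xi_u(t')=\Pi\iint H(y,s-t')\,u(y,s)\,d\nu(y)\,ds,$$
and $\mathcal A=\frac12(\mathcal L+1-\mathcal K)$. Under the Fourier transform $\hat u_b(x)=\int e^{ibs}u(x,s)\,ds$, these operators become $U_\gamma^b$, $L_b$, $K_b$ and $A_b$. The operator $\mathcal A$ preserves continuity and enlarges the support in $s$ by at most a constant $R'\ge R$.

**Lemma 7.** $|\mathcal C_t(\mathcal Au)-\mathcal C_t(u)|\lesssim e^{-t}\|u\|_*$.

*Proof.* It suffices to bound $\mathcal C_t(\mathcal Lu)-\mathcal C_t(u)$ and $\mathcal C_t(\mathcal Ku)$.

By equivariance, $\mathcal U_\gamma F(x,s)=\Phi(x,z,s)$ with $z=\gamma^{-1}(-\gamma x)$. Here $|x-z|\gtrsim_\gamma1$, so (6) gives
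$$|\mathcal U_\gamma F-F|(x,s)\lesssim_\gamma e^{-s}.$$
By unitarity, translation invariance of $ds$, and the identity in (8),
$$\mathcal C_t(u)=\sum_\gamma\iint p_\gamma(x)\,\langle\mathcal U_\gamma u(x,s),\,\mathcal U_\gamma F(x,s+t)\rangle\,d\nu(x)\,ds .$$
Replacing $\mathcal U_\gamma F$ by $F$ turns this finite sum into $\mathcal C_t(\mathcal Lu)$, with error $\lesssim e^{-t}\|u\|_*$.

Next, let $\xi$ be an invariant vector, and apply (15) to the constant map $\Psi=\xi$. The left side is $\langle\xi,\int_X\Pi\Phi\,dm\rangle=0$, and $u_\Psi=H\xi$. So $|\mathcal C_t(H\xi)|\lesssim e^{-t}|\xi|$ for all real $t$. Therefore
$$|\mathcal C_t(\mathcal Ku)|=\Big|\int\mathcal C_{t+t'}\big(H\xi_u(t')\big)\,dt'\Big|\lesssim e^{-t}\int e^{-t'}|\xi_u(t')|\,dt'\le e^{-t}e^R\|u\|_* .\qquad∎$$

**Conclusion.** Let $\|\Psi\|_{\rm Lip}\le1$, and put $u=u_\Psi$ and $u_j=\mathcal A^ju$. Apply Plancherel's theorem, then Proposition 6, then Plancherel's theorem again, to $u(x,\cdot)$ and to $u(x,\cdot)-u(y,\cdot)$:
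$$\iint|u_j|^2\,d\nu\,ds=\frac1{2\pi}\int\|A_b^j\hat u_b\|^2\,db\le\theta^j\int\big(\|u(\cdot,s)\|^2+[u(\cdot,s)]^2\big)\,ds\lesssim\theta^j .$$
The function $u_j$ is supported in $|s|\le(j+1)R'$. By Cauchy–Schwarz, for some $c>0$,
$$\iint|u_j|\,d\nu\,ds\lesssim\sqrt{(j+1)\theta^j}\lesssim e^{-cj},\qquad\text{and so}\qquad\|u_j\|_*\lesssim e^{(j+1)R'}e^{-cj}.$$
Since $|F|\le1$, Lemma 7 gives, for every integer $k\ge0$,
$$|\mathcal C_t(u)|\le|\mathcal C_t(u_k)|+\sum_{j<k}|\mathcal C_t(u_{j+1})-\mathcal C_t(u_j)|\lesssim e^{-ck}+e^{-t+kR'}.$$
Take $k=\lfloor t/(2R')\rfloor$. Together with (15), this proves Theorem B with $\eta=\min\big(\frac12,\frac c{2R'}\big)$. By Section 2, it also proves Theorem A. ∎

**Remark (the gap is necessary).** Suppose that the conclusion of Theorem B holds for some $\rho$ with constants $C,\eta$. Let $\xi$ be a unit vector with $\Pi\xi=0$, and put
$$\Phi(v)=\Psi(v)=\sum_\gamma\chi(\gamma v)\rho(\gamma)^{-1}\xi .$$
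Then $\Phi$ is equivariant, $\Pi\Phi=0$, and $\|\Phi\|_{\rm Lip}$ is bounded in terms of $\chi$. By (χ1), the correlation at time $t$ is $1+O_t(\max_{\gamma\in S}|\rho(\gamma)\xi-\xi|)$. Fixing a large $t$ shows that $\rho$ has a gap depending only on $\Gamma,S,C,\eta$.
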